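# Rigidity of Sierpiński Carpet Fractafolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every quasisymmetric homeomorphism between connected open subsets of self-similar cubical Sierpiński carpets in $\mathbb R^n$, $n\ge2$, or of their blowups, is affine. We also show that every quasi-isometry between blowups lies at bounded distance from an affine bijection. For the standard carpets, the Renault–Deaconu groupoid acting on the fractafold bundle, together with the symmetries of the cube, therefore accounts for all quasisymmetries and quasi-isometries between fibers. Our results extend the rigidity theorem of Bonk and Merenkov to all dimensions and prove their conjecture on weak tangents.

*Mathematics Subject Classification:* 28A80; 30L10; 22A22; 51F30

## 1 Introduction

Our aim is to determine all the symmetries of a Sierpiński carpet and of its blowups. In [22] Strichartz associated with an iterated function system a family of unbounded blowups $L(x)$, one for each infinite word $x$. Ionescu and Kumjian [12] gathered these into a fractafold bundle on which the Renault–Deaconu groupoid $\mathcal G$ of the shift acts. They were led to the bundle by the impression that a single generic blowup has no natural symmetries. One would like to know whether this is true, and whether $\mathcal G$ misses any symmetries. Carpets have too many homeomorphisms for these to be topological questions. We answer them for quasisymmetric maps, which include all bi-Lipschitz maps, and for quasi-isometries.

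We work with *cubical carpets*, obtained from the unit cube in $\mathbb R^n$ by repeatedly removing a fixed pattern of interior subcubes. The pattern need not be symmetric. Our main result is a Liouville theorem: a quasisymmetric homeomorphism between connected open subsets of two such carpets, or of their blowups, is affine (Theorem 4.6). In particular, every quasisymmetric homeomorphism between two cubical carpets is an isometry (Corollary 4.7).

We deduce that every quasi-isometry between blowups is a bounded perturbation of an affine bijection (Theorem 5.1). For the standard carpets, the groupoid of all quasisymmetries between the blowups is the semidirect product of $\mathcal G$ and the symmetry group of the cube (Theorem 5.2). For every cubical carpet, a generic blowup has no nontrivial symmetry of either kind (Proposition 5.3).

Bonk and Merenkov [4, 5] proved that quasisymmetric self-maps of the standard planar carpets are isometries. In the introduction of [4] they conjectured that normalized quasisymmetric maps between weak tangents of these carpets exist only when the tangents are isometric, and they proved one case. Corollary 4.8 settles this conjecture. Other planar carpets are studied in [24] and in the recent preprint [23], and we claim no priority for the planar case of Corollary 4.7. Local rigidity theorems for planar round carpets and Kleinian limit sets are due to Merenkov [15, 16]; see also [3]. The planar theory rests on Bonk's uniformization by round carpets [1], which is not available when $n\ge3$. For sets whose holes are already round, rigidity in all dimensions is proved in [2].

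In place of uniformization we prove an analogue of Newman's theorem on periodic homeomorphisms [18] (Theorem 3.5). It implies that a local quasisymmetry has only finitely many magnifications. The periodicity of the carpet along rows of cells then forces the map to be affine.

Section 2 contains the definitions and the geometric facts that we need. The Newman-type theorem is proved in Section 3 and the Liouville theorem in Section 4. Section 5 treats quasi-isometries and the fractafold bundle. We close with examples, which show in particular that "affine" cannot be replaced by "similarity" in general.

## 2 Carpets and their tangents

In this section we describe a class of unbounded sets that contains the blowups and is closed under rescaling and limits. We show that homeomorphisms respect the holes of these sets and that quasisymmetric maps pass to limits.

All subsets of $\mathbb R^n$ carry the Euclidean metric. We write $B(z,r)$ for an open ball, $E^\circ$ for the interior of $E$, and $|E|$ for its Lebesgue measure. A *homothety* is a map $t\mapsto at+b$ with $a>0$.

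Fix integers $n\ge2$ and $p\ge3$, and cut $I=[0,1]^n$ into $p^n$ equal closed cubes. Discard at least one of them, and let $H$ be the interior of the union of the discarded cubes. We assume:

- **(C1)** $\overline H\subset I^\circ$, and $\mathbb R^n\setminus\overline H$ is connected.
- **(C2)** If $B$ is a sufficiently small ball about a point of $\partial H$, then $B\cap H$ and $B\setminus\overline H$ are connected.

For instance, $\overline H$ may be any union of disjoint boxes of the subdivision lying in $I^\circ$. The remaining cubes are $F_1(I),\dots,F_N(I)$, where $F_i(t)=(t+d_i)/p$ and $d_i\in\mathbb Z^n$. The invariant set $K$ of $(F_1,\dots,F_N)$ is a *cubical carpet* with base $p$. It has measure zero and contains $\partial I$. If $p$ is odd and only the central cube is discarded, we obtain the *standard carpet* $S_p^n$.

Let $W=\{1,\dots,N\}$. As in [12], for $x\in W^\infty$ we put
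$$F_{x(k)}=F_{x_k}\circ\dots\circ F_{x_1},\qquad L(x)=\bigcup_kF_{x(k)}^{-1}(K).$$

For subsets of $\mathbb R^n$, write $X_j\to X$ if on each bounded set $X_j$ coincides with $X$ for all large $j$. A *normalized tangent* of $K$ is a nonempty limit $X$ of sets $Y_j=p^{k_j}K-a_j$, where $k_j\to\infty$ and $a_j\in\mathbb Z^n$. After passing to a subsequence, for each $\ell\in p^{\mathbb Z}$ the grid with vertex set $\ell\mathbb Z^n-a_j$ is eventually independent of $j$. We regard these nested grids as part of the structure of $X$.

A *tangent* is the image of a normalized tangent, with its grids, under a homothety whose ratio is in $p^{\mathbb Z}$. It is normalized precisely when its unit grid has vertex set $\mathbb Z^n$. Every $L(x)$ is a normalized tangent. By a diagonal argument, a sequence of normalized tangents that meet a fixed bounded set has a subsequence converging to a normalized tangent. Likewise, every pointed Hausdorff limit of magnifications of $K$ with ratios tending to infinity is a dilate of a tangent.

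By a *fractafold* modelled on $K$ we mean a subset of $\mathbb R^n$ that coincides, near each of its points, with a tangent of $K$. Open subsets of tangents are fractafolds. So are open subsets of $K$: near $t\in K$, the set $K$ agrees with $\bigcup_kF_i^{-k}(K)$, where $F_i$ fixes a vertex of $I$ closest to $t$.

Let $X$ be a tangent. For a closed grid cube $Q$, let $\alpha_Q$ be the homothety taking $I$ onto $Q$. We call $Q$ a *cell* if $Q^\circ$ meets $X$. In that case $X\cap Q=\alpha_Q(K)\supset\partial Q$. Two cells of equal side are *adjacent* if they share an $(n-1)$-dimensional face, and a *chain* is a sequence of successively adjacent cells. A *hole* is a component of $\mathbb R^n\setminus X$. The bounded holes are the components of the sets $\alpha_Q(H)$, with $Q$ a cell.

**Lemma 2.1.** *There are constants $c,C>0$, depending only on $K$, such that every tangent $X$ has the following properties.*

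1. *The cells of side $\ell$ containing a given point are connected by chains of such cells. The same holds for those lying in a given larger cell. Two cells of side $\ell$ at distance at most $a\ell$ are joined by a chain whose length is bounded in terms of $a$ and $K$.*
2. *If $Q$ is a cell, then $X\cap Q^\circ$ is connected and dense in $X\cap Q$.*
3. *Distinct holes satisfy $\operatorname{dist}(D,D')\ge c\min\{\operatorname{diam}D,\operatorname{diam}D'\}$. In particular, at most one hole is unbounded. A bounded hole $D$ contains a ball of radius $c\operatorname{diam}D$. Each ball $B(z,r)$ with $z\in X$ contains a hole of diameter at least $cr$.*
4. *If $D$ is a hole, then $\partial D$ and $\mathbb R^n\setminus\overline D$ are connected.*
5. *Distinct points $s,t\in X$ lie in a connected subset of $X\cap B(s,C|s-t|)$. Moreover, $t$ lies in an unbounded connected subset of $X\setminus B(s,|s-t|/C)$.*

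*Proof.* (1) It suffices to prove the first two assertions for the sets $Y_j$, which we do by downward induction on $\ell$. If a point is interior to a cell of side $p\ell$, the first assertion follows from (C2). Otherwise (C1) shows that the cells of sides $\ell$ and $p\ell$ have the same union near that point. The second assertion follows from (C1), which also shows that adjacent cells have adjacent subcells.

For the third assertion, we may assume $a\ge1$. Enclose the two cells in cells of the least side greater than $a\ell$. These intersect, so the first two assertions give a chain inside a union of at most $2^n$ of the larger cells.

(2) For a proper subcell $Q'$ of $Q$, the set $\partial Q'\cap Q^\circ$ is obtained from $\partial Q'$ by deleting some faces, no two of them opposite. It is therefore connected. By (1), the union of these sets over the subcells of a given side is connected. These unions increase as the side decreases, and together they are dense in $X\cap Q$.

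(3) and (4). By (C2) the components of $H$ have disjoint closures. Hence, if $Q$ is a cell of side $\ell$, each component of $\alpha_Q(H)$ is at distance at least $\ell/p$ from the others and from $\partial Q$. This gives the separation inequality when one of the holes is bounded, both in $X$ and in $Y_j$. The assertions about balls are clear. For a bounded hole $D$, condition (C1) implies that $\mathbb R^n\setminus\overline D$ is connected. Then $\partial D$ is connected because $\mathbb R^n$ is unicoherent.

Suppose that the union $\Omega$ of the unbounded holes is nonempty. Let $V$ be an open axis-parallel cube meeting both $\Omega$ and $X$, and take $\ell$ much larger than $\operatorname{diam}V$. For large $j$, the set $\Omega\cap V$ is covered by holes of $Y_j$ whose closures are unions of grid cubes of side $\ell$. By separation only one such hole $E$ meets $V$.

At most one hyperplane of this grid in each direction meets $V$. Thus $E$ agrees in $V$ with a cone whose vertex lies in $V$. It follows that $V\cap\partial E$ is connected. The sets $V\cap E$ and $V\setminus\overline E$ are connected by (C2), or by inspection if $E$ is the exterior of $Y_j$. Since $V\cap E$ misses $X$, it equals $V\cap\Omega$. Letting $V$ increase, we find that $\Omega$, $\partial\Omega$ and $\mathbb R^n\setminus\overline\Omega$ are connected.

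(5) The first assertion follows from (1) and (2), applied to cells of side comparable to $|s-t|$. For the second, let $\ell$ be the largest power of $p$ with $2\sqrt n\,\ell\le|s-t|$. The edges of the cells of side $\ell$ form an unbounded graph in $X$. The edges meeting $B(s,\ell/4)$, if there are any, have a common vertex. Deleting this vertex and its edges leaves a connected graph, because this is true for a single cube and adjacent cells share at least two vertices. Attach to this graph the set $X\cap Q$, where $Q$ is a cell of side $\ell$ containing $t$. ∎

In particular, tangents are connected, and an unbounded hole has unbounded boundary. From now on $K'\subset\mathbb R^n$ is a second cubical carpet, with base $p'$, and $X'$ is a tangent of $K'$.

**Lemma 2.2.** *Let $f$ be a homeomorphism of an open set $U\subset X$ onto an open subset of $X'$, and let $D$ be a hole of $X$.*

1. *Each $z\in U\cap\partial D$ has a neighborhood in $\partial D$ that is mapped into the boundary of a hole of $X'$.*
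2. *Suppose that $D$ is bounded and $\partial D\subset U$, or that $f$ maps $X$ onto $X'$. Then $f(\partial D)=\partial D'$ for a hole $D'$ of $X'$.*

*Proof.* Use a sufficiently fine grid. Near $z$, the set $\partial D$ is a finite union of faces $\Delta=Q\cap Q_1$ containing $z$, where $Q$ is a cell with $X\cap Q\subset U$ and $Q_1\subset\overline D$ is a grid cube. Fix one of these faces.

By the Jordan–Brouwer theorem, the sphere $\Sigma=f(\partial Q)$ is the common boundary of its two complementary components. The connected set $f(X\cap Q^\circ)$ misses one of them, say $\Omega$.

Let $w$ be the image of a relative interior point of $\Delta$. The set $X\cap Q$ is a neighborhood of that point in $X$. Hence there is $r>0$ with
$$X'\cap\Omega\cap B(w,2r)=\varnothing,\qquad \Omega\not\subset B(w,2r).$$
Every point of $\Omega\cap B(w,r)$ can be joined in $\Omega$ to the complement of $B(w,2r)$, so it lies in a hole of diameter at least $r$. By Lemma 2.1(3), all points of $\Omega$ sufficiently near $w$ lie in a single hole $D'$. Thus a neighborhood of $w$ in $\Sigma$ lies in $\partial D'$.

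Holes have disjoint closures, so $D'$ is locally constant as a function of $w$. Therefore $f(\Delta)\subset\partial D'$. All the faces contain $z$, so they give the same $D'$. This proves (1).

In (2), connectedness of $\partial D$ gives $f(\partial D)\subset\partial D'$. This subset is closed, and it is open in $\partial D'$ by (1) applied to $f^{-1}$. Since $\partial D'$ is connected, equality holds. ∎

In the situation of (2) we write $D'=fD$.

Recall that an embedding $f$ is *$\eta$-quasisymmetric*, where $\eta$ is a homeomorphism of $[0,\infty)$, if
$$|s-t|\le a|s-w|\quad\Longrightarrow\quad |f(s)-f(t)|\le\eta(a)\,|f(s)-f(w)|.$$
Inverses and compositions of such maps are quasisymmetric, with control on $\eta$. A family of $\eta$-quasisymmetric maps that is bounded at two points is locally bounded and equicontinuous, and a nonconstant limit is $\eta$-quasisymmetric [10, Chapter 10].

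An *$\eta$-chart* is an $\eta$-quasisymmetric homeomorphism from an open subset of a tangent onto an open subset of a tangent.

**Lemma 2.3.** *Let $f$ be $\eta$-quasisymmetric on $X\cap Q_0$, where $Q_0$ is a cell. Let $Q$ range over the subcells of $Q_0$ of a given side, and put $\delta_Q=\operatorname{diam}f(X\cap Q)$. Then $\sum_Q\delta_Q^n$ is at most $C(n,\eta)$ times the measure of the $(\max_Q\delta_Q)$-neighborhood of $f(X\cap Q_0)$.*

*Proof.* The vertices $\alpha_Q(0)$ lie in $X$, and their mutual distances are at least the common side. Hence the balls $B\big(f(\alpha_Q(0)),\,\delta_Q/(4\eta(\sqrt n))\big)$ are disjoint. They lie in the neighborhood in question. ∎

**Lemma 2.4.** *Let $X_j$, $X_j'$ be normalized tangents of $K$, $K'$, let $z_j\in X_j\cap I$, and let $R_j\to\infty$. Let $f_j:X_j\cap B(z_j,R_j)\to X_j'$ be $\eta$-charts. Assume that $f_j(z_j)$ is bounded and that $\operatorname{diam}f_j(X_j\cap B(z_j,1))$ is bounded away from $0$ and $\infty$.*

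*Then, along a subsequence, $X_j\to X$, $X_j'\to X'$, and $f_j$ converges locally uniformly to an $\eta$-quasisymmetric homeomorphism of $X$ onto $X'$.*

*Proof.* Only surjectivity needs an argument. Fix $r>1$, and let $\rho_j$ be the distance from $f_j(z_j)$ to $f_j(X_j\cap\partial B(z_j,r))$. Quasisymmetry gives $\rho_j\ge\mathrm{const}/\eta(1/r)$.

The set $f_j(X_j\cap B(z_j,r))$ meets $X_j'\cap B(f_j(z_j),\rho_j)$ in a relatively open and closed set. By Lemma 2.1(5) it contains $X_j'\cap B(f_j(z_j),\rho_j/C)$. Now let $j\to\infty$ and then $r\to\infty$. ∎

## 3 Quasisymmetries of a tangent

In this section we show that the quasisymmetric homeomorphisms of a tangent $X$ all have the same distortion function. We then use a degree argument to show that none of them, apart from the identity, has bounded displacement or fixes an open set pointwise. Unspecified constants depend only on $K$.

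Write $\operatorname{osc}(u,E)=\sup_Eu-\inf_Eu$. By Lemma 2.2, the sum $\sum_D\operatorname{osc}(u,\partial D)^n$ is unchanged when $u$ is composed with a homeomorphism of $X$. In the plane this energy is studied in [19]. It corresponds to the carpet modulus of [4], which derives from Schramm's work [21]. Our estimates follow the scheme of Heinonen and Koskela [11], and the device of omitting a large hole comes from [1].

**Lemma 3.1.** *There is $\varepsilon_0>0$, depending only on $K$, with the following property. Let $u=v\circ g$, where $g$ is a quasisymmetric homeomorphism of $X$ and $v:\mathbb R^n\to[0,1]$ is Lipschitz. For $i=0,1$, suppose that $u=i$ on a connected set $E_i\subset X$, that $z_i\in E_i$, and that $E_i\not\subset B(z_i,\rho)$, where $\rho=|z_0-z_1|$. Then for every hole $D_0$,*
$$\sum_{D\ne D_0}\operatorname{osc}(u,\partial D)^n\ge\varepsilon_0 .$$

*Proof.* Put $\omega_D=\operatorname{osc}(u,\partial D)\le1$. Let $\varepsilon$ be the sum in the statement, which we may assume finite. Let $\mu(R)$ be the part of this sum coming from holes contained in $R$. Extend $u$ to each hole $D$ as a constant chosen from $u(\partial D)$. Write $u_Q$ for the Lebesgue mean of $u$ over a cell $Q$.

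Let $R$ be a cell of side $\ell$ or the union of two adjacent cells of side $\ell$. We claim that
$$\frac1{|R|^2}\iint_{R\times R}|u(s)-u(t)|\,ds\,dt\le C\ell^{1-n}\sum_{D\subset R}\omega_D(\operatorname{diam}D)^{n-1}.\tag{3.1}$$
For $\ell'<\ell$, the box $R$ is covered by its cells $Q$ of side $\ell'$ and the closures of finitely many holes $D\subset R$. Put $\delta_Q=\operatorname{diam}g(X\cap Q)$. A segment $J\subset R$ is connected, so
$$\operatorname{osc}(u,J)\le\sum_{\overline D\cap J\ne\varnothing}\omega_D+\operatorname{Lip}(v)\sum_{Q\cap J\ne\varnothing}\delta_Q .$$
Integrate the right side over the maximal segments in a coordinate direction. The first sum contributes at most $\sum_{D\subset R}\omega_D(\operatorname{diam}D)^{n-1}$. The second contributes $\operatorname{Lip}(v)$ times
$$\sum_Q\delta_Q\,\ell'^{\,n-1}\le\Big(\sum_Q\delta_Q^n\Big)^{1/n}\Big(\sum_Q|Q|\Big)^{1-1/n}.$$
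This tends to zero with $\ell'$, by Lemma 2.3 and because $|X|=0$. Passing from $s$ to $t$ one coordinate at a time now gives (3.1). Its constant is independent of $g$ and $v$.

By Lemma 2.1(3), $\sum_{D\subset R}(\operatorname{diam}D)^n\le C\ell^n$. So (3.1) and Hölder's inequality give, for cells $Q,Q'\subset R$ of side at least $\ell/p$,
$$|u_Q-u_{Q'}|\le C\mu(R)^{1/n}+C(\operatorname{diam}D_0/\ell)^{n-1}.\tag{3.2}$$
The last term is present only if $D_0\subset R$.

Let $m$ be a positive integer to be chosen, and let $\ell_1$ be the largest power of $p$ with $4\sqrt n\,\ell_1\le\rho$. Put $\ell=\ell_1$ if $\operatorname{diam}D_0\le\sqrt n\,p^{-m}\ell_1$, and put $\ell=p^{-m}\ell_1$ otherwise. At most one cell $Q_*$ of side $\ell$ contains $D_0$. If there is one, then $\operatorname{diam}D_0/\ell\le\sqrt n\,p^{-m}$.

Call a cell $Q$ of side $\ell'\le\ell$ *heavy* if $\mu(Q)>\varepsilon\ell'/\ell$. The maximal heavy cells have disjoint interiors, so their sides add up to at most $\ell$. Their diameters and that of $Q_*$ therefore add up to at most $\rho/2$. The function $|\cdot-z_i|$ takes every value in $[0,\rho]$ on $E_i$. Hence there is $w_i\in E_i$ with $|w_i-z_i|\le\rho$ that lies neither in a heavy cell nor in $Q_*$.

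Choose nested cells $Q_i^k\ni w_i$ of sides $p^{-k}\ell$, $k\ge0$. The means over these cells tend to $u(w_i)=i$. By (3.2),
$$|u_{Q_i^0}-i|\le C\sum_{k\ge0}(\varepsilon p^{-k})^{1/n}\le C\varepsilon^{1/n}.$$
By Lemma 2.1(1), $Q_0^0$ and $Q_1^0$ are joined by a chain of distinct cells whose length is bounded in terms of $m$ and $K$. At most two steps of the chain involve $Q_*$. Applying (3.2) to each step, we obtain
$$1\le C(m)\varepsilon^{1/n}+Cp^{-m(n-1)},$$
where the last constant is independent of $m$. Choose $m$ so that the last term is at most $1/2$. ∎

**Lemma 3.2.** *For every $\varepsilon>0$ there is $M=M(K,\varepsilon)$ with the following property. Given $z\in X$ and $r>0$, there are a hole $D_0$ and a Lipschitz function $v:\mathbb R^n\to[0,1]$ such that $v=0$ on $B(z,r)$, $v=1$ outside $B(z,Mr)$, and*
$$\sum_{D\ne D_0}\operatorname{osc}(v,\partial D)^n<\varepsilon.$$

*Proof.* For a hole $D$, let $J_D$ be the interval $\{\log|t-z|:t\in\overline D,\ t\ne z\}$. Lemma 2.1(3) has three consequences.

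First, if $|J_D|\le1$ and $J_D$ meets $[a,a+1]$, then $D\subset B(z,e^{a+2})$ and $|J_D|\le e^{1-a}\operatorname{diam}D$. Comparing volumes, the sum of $|J_D|^n$ over these holes is at most $C$.

Second, if $|J_D|>1$ and $a\in J_D$, then $\operatorname{diam}D\ge e^a/2$ and $\operatorname{dist}(z,D)\le e^a$. For a given $a$ there are at most $C$ such holes.

Third, if $D\ne D'$ and $J_D\cap J_{D'}\supset[a,b]$, then $2e^a\ge c(e^b-e^a)$. Hence $|J_D\cap J_{D'}|\le C_1$ for a constant $C_1\ge1$.

For a bounded interval $T$ with $|T|\ge1$, define
$$v_T(t)=\frac{\big|T\cap(-\infty,\log|t-z|]\big|}{|T|}.$$
Then $\operatorname{osc}(v_T,\partial D)\le|J_D\cap T|/|T|$. Suppose that $\lambda\ge1$ and $|J_D\cap T|\le\lambda$ for all $D\ne D_0$. The first two observations give
$$\sum_{D\ne D_0}\operatorname{osc}(v_T,\partial D)^n\le C_2(\lambda/|T|)^{n-1}.$$

Choose $a\ge1$ with $C_2a^{1-n}<\varepsilon$. Put $\log M=C_1a^2$ and $T_0=[\log r,\log Mr]$. If some hole $D_0$ has $|J_{D_0}\cap T_0|\ge C_1a$, take $T=J_{D_0}\cap T_0$ and $\lambda=C_1$. Otherwise take $T=T_0$, $\lambda=C_1a$ and any $D_0$. In both cases $v=v_T$ works. ∎

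**Theorem 3.3.** *There is a function $\eta_0$, depending only on $K$, such that every quasisymmetric homeomorphism of a tangent of $K$ onto itself is $\eta_0$-quasisymmetric.*

*Proof.* Let $g$ be such a map, let $M=M(K,\varepsilon_0)$, and let $C$ be as in Lemma 2.1(5). We claim that
$$|s-t|\le|s-w|\quad\Longrightarrow\quad|g(s)-g(t)|\le C^2M\,|g(s)-g(w)|.\tag{3.3}$$
Suppose not, and put $r=C|g(s)-g(w)|$. There is a connected subset of $X\cap B(g(s),r)$ containing $g(s)$ and $g(w)$. There is also an unbounded connected subset of $X\setminus B(g(s),Mr)$ containing $g(t)$. Let $E_0$ and $E_1$ be their preimages.

Take $v$ and $D_0$ from Lemma 3.2, with center $g(s)$. Since $g$ permutes the boundaries of the holes, $v\circ g$ contradicts Lemma 3.1 with $z_0=s$, $z_1=t$ and the omitted hole $g^{-1}D_0$. This proves (3.3).

Finally, an embedding of a connected doubling space in a doubling space that satisfies (3.3) is quasisymmetric, with distortion depending only on the constant in (3.3) and the doubling constants [10, Theorem 10.19]. ∎

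We turn to the degree argument. Let $\widehat X=X\cup\{\infty\}\subset\mathbb S^n$. By Lemma 2.1(3), the holes have disjoint closures in $\mathbb S^n$, and their spherical diameters tend to zero.

Let $\beta:\widehat X\to\mathbb R^n\setminus\{0\}$ be continuous. For a bounded hole $D$, let $d(\beta,D)$ be the Brouwer degree at $0$ of any continuous extension of $\beta|_{\partial D}$ to $\overline D$. We call $\beta$ *trivial at* a hole $D$ if $\beta(\partial D)$ lies in a closed ball omitting $0$. For bounded $D$ this implies $d(\beta,D)=0$.

If $\beta$ is trivial at the unbounded hole, or if there is no such hole, then
$$\sum_{D\text{ bounded}}d(\beta,D)=0,\tag{3.4}$$
with finitely many nonzero terms. Indeed, extend $\beta$ over each hole with values in the closed convex hull of its boundary values. The extension is continuous on $\mathbb S^n$, and its zeros lie in finitely many bounded holes. The sum is its degree on a large ball. That degree vanishes, because the extension tends to a nonzero vector at infinity.

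**Lemma 3.4.** *Let $D_1\ne D_2$ be bounded holes and let $z\in D_1$. There is a continuous map $\psi:\widehat X\to\mathbb R^n\setminus\{0\}$, Lipschitz on $X$, such that:*

1. *$\psi(t)$ is within $1/10$ of $(t-z)/|t-z|$ for all $t\in\partial D_1$;*
2. *for each hole $D\ne D_1,D_2$, the set $\psi(\partial D)$ lies within $1/10$ of some unit vector.*

*Proof.* Closures are taken in $\mathbb S^n$. Fix $z_2\in D_2$. Since $\mathbb S^n\setminus\overline D_1$ is connected, some homeomorphism $\theta$ of $\mathbb S^n$ fixes $\overline D_1$ pointwise and sends $z_2$ to $\infty$. Define
$$\varphi=\frac{\theta-z}{|\theta-z|}:\mathbb S^n\setminus\{z,z_2\}\to\mathbb S^{n-1}.$$
Only finitely many holes $D\ne D_1,D_2$ have $\operatorname{diam}\varphi(\overline D)\ge1/20$. We modify $\varphi$ in pairwise disjoint neighborhoods of their closures.

Let $D$ be one of these holes. By Lemma 2.1(4), $\overline D$ has a compact neighborhood $V$ missing $\overline D_1\cup\overline D_2$ and an arc from $z$ to $z_2$. By Borsuk's lemma, the inclusion of $V$ in $\mathbb S^n\setminus\{z,z_2\}$ is null-homotopic. Hence there is a homotopy $\Phi:V\times[0,1]\to\mathbb S^{n-1}$ from $\varphi|_V$ to a constant.

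Choose an open neighborhood $V_1$ of $\overline D$ with closure in $V^\circ$. If $V_1$ is small enough, every other hole whose closure meets $V_1$ lies in $V$, and its image under each $\Phi(\cdot,a)$ has diameter less than $1/20$.

The closures of the holes form a null sequence of disjoint compact sets. Collapsing each of them to a point therefore gives a compact Hausdorff quotient of $\mathbb S^n$ [7, Chapter I]. By Urysohn's lemma, there is a continuous $\chi:\mathbb S^n\to[0,1]$ that is constant on each hole, equals $1$ on $\overline D$, and vanishes outside $V_1$. Replace $\varphi(t)$ by $\Phi(t,\chi(t))$ on $V$.

After these modifications, $\operatorname{diam}\varphi(\overline D)\le1/20$ for all $D\ne D_1,D_2$. Let $\psi$ be the restriction of a smooth map $\mathbb S^n\to\mathbb R^n$ that is within $1/20$ of $\varphi$ on $\widehat X$. ∎

The next proof averages over a compact group and counts degrees modulo a prime, as in proofs of Newman's theorem [9, 18]. The use of metric control to handle infinite profinite groups comes from work on the Hilbert–Smith conjecture [14, 17, 20].

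**Theorem 3.5.** *Let $h$ be a quasisymmetric homeomorphism of a tangent $X$ onto itself. Suppose that $\sup_t|h(t)-t|<\infty$, or that $h$ is the identity on a nonempty open subset of $X$. Then $h$ is the identity.*

*Proof.* By Theorem 3.3, all powers $h^k$, $k\in\mathbb Z$, are $\eta_0$-quasisymmetric. In the second case they have two common fixed points.

In the first case, Lemmas 2.1(3) and 2.2 show that $hD=D$ for all sufficiently large bounded holes $D$. Each $t\in X$ is within a uniformly bounded distance of such a hole of uniformly bounded diameter. Apply quasisymmetry to $t$ and two points of $\partial D$ at distance $\operatorname{diam}D$. This gives $\sup_{k,t}|h^k(t)-t|<\infty$.

In both cases, the Arzelà–Ascoli theorem shows that the closure $G$ of $\{h^k\}$ under locally uniform convergence is a compact abelian group of $\eta_0$-quasisymmetric homeomorphisms. It acts continuously on $\widehat X$. There are a bounded hole $D_1$ and a ball $B(z,r)\subset D_1$ such that
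$$gD_1=D_1,\qquad |g(t)-t|\le r/10\qquad(g\in G,\ t\in\partial D_1).\tag{3.5}$$
In the first case take a very large hole. In the second take one whose boundary is fixed pointwise.

By separation, the stabilizer in $G$ of each bounded hole is open. These stabilizers have trivial intersection, because small holes accumulate at every point of $X$. Thus $G$ is profinite.

Suppose that $G$ is nontrivial, and replace it by a nontrivial Sylow pro-$q$ subgroup, for some prime $q$. Then the size of every orbit of holes is a power of $q$, and some bounded hole $D_2$ is not invariant.

We first show that
$$d(\beta\circ g,D)=d(\beta,gD)\tag{3.6}$$
for all $g\in G$, all bounded $D$ and all $\beta$. The only bounded component of $\mathbb R^n\setminus g(\partial D)$ is $gD$. So the product formula for degrees [8, Section 5] gives
$$d(\beta\circ g,D)=e(g,D)\,d(\beta,gD),$$
where $e(g,D)$ is the degree of $g|_{\partial D}$ about a point of $gD$. By (3.5), $e(g,D_1)=1$.

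For $D\ne D_1$, take $\psi$ from Lemma 3.4 for the pair $D_1,gD$. Both $\psi$ and $\psi\circ g$ have degree $1$ at $D_1$. By (3.4), $d(\psi,gD)=-1=d(\psi\circ g,D)$. Hence $e(g,D)=1$, proving (3.6).

Now take $\psi$ from Lemma 3.4 for the pair $D_1,D_2$. Using Haar probability measure, put
$$b(t)=\int_G\psi(g(t))\,dg,\qquad t\in\widehat X .$$
This map is continuous and $G$-invariant. Let $Q$ range over the subcells of side $\ell$ of a fixed cell $Q_0$. Jensen's inequality gives
$$\sum_Q\big(\operatorname{diam}b(X\cap Q)\big)^n\le\operatorname{Lip}(\psi)^n\int_G\sum_Q\big(\operatorname{diam}g(X\cap Q)\big)^n\,dg .$$
The sets $g(X\cap Q_0)$ lie in one compact subset of $X$, which has measure zero. By Lemma 2.3 and equicontinuity, the right side tends to zero with $\ell$. Hence $|b(\widehat X)|=0$.

Choose $w\notin b(\widehat X)$ with $|w|<1/10$, and put $\beta=b-w$. By (3.5), $\beta(t)$ is within $4/10$ of $(t-z)/|t-z|$ on $\partial D_1$. Thus $d(\beta,D_1)=1$.

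Any other invariant hole, including the unbounded one if it exists, differs from $D_2$. So $\beta$ is trivial at that hole. By (3.6), $d(\beta,\cdot)$ is constant on each remaining orbit, and these orbits have sizes divisible by $q$. Equation (3.4) now gives $0\equiv1\pmod q$, a contradiction. ∎

## 4 Local quasisymmetries are affine

In this section we prove the main theorem. Rescaling turns Theorem 3.5 into a gap property, an identity theorem and a finiteness property for charts. In the plane, closely related statements follow from uniformization and Merenkov's theory of Schottky maps [3, 15]. We then apply these properties along rows of cells.

**Proposition 4.1.** *For every $\eta$ there is $\varepsilon=\varepsilon(K,\eta)>0$ with the following property. Let $X$ be a tangent, let $z\in X$, and let $h:X\cap B(z,r)\to X$ be an $\eta$-chart with $|h(t)-t|\le\varepsilon r$ everywhere. Then $h$ is the identity on $X\cap B(z,r/2)$.*

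*Proof.* Consider a counterexample for a given $\varepsilon$. Put $\delta(t)=|h(t)-t|$ and $R=1/(8\varepsilon)$. Start at a point $t\in X\cap B(z,r/2)$ with $\delta(t)>0$. Whenever $X\cap B(t,R\delta(t))$ contains a point where $\delta>2\delta(t)$, move to that point.

The radii of all the balls involved add up to at most $2R\varepsilon r=r/4$, so the balls stay in $B(z,r)$. Since $\delta$ is bounded, the process stops. At the last point $t$ we have $\delta\le2\delta(t)$ on $X\cap B(t,R\delta(t))$.

Conjugate by a homothety so that $X$ is normalized, $t\in I$ and $1\le\delta(t)<p$. The displacement is then at most $2p$ on $X\cap B(t,R)$. For large $R$, this and quasisymmetry give the normalization required in Lemma 2.4. If there were counterexamples with $\varepsilon\to0$, a limit would be a quasisymmetric homeomorphism of a tangent onto itself, different from the identity and with bounded displacement. This contradicts Theorem 3.5. ∎

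A map from a fractafold to a metric space $Y$ is a *local quasisymmetry* if each point has an open neighborhood that is mapped quasisymmetrically onto an open subset of $Y$.

**Proposition 4.2.** *Let $f,g:U\to Y$ be local quasisymmetries on a connected fractafold. If they agree on a nonempty open set, then $f=g$.*

*Proof.* Let $O$ be the interior of $\{f=g\}$, and suppose that $z\in U$ lies in $\overline O\setminus O$. Near $z$, the set $U$ agrees with a tangent $X$, and $h=g^{-1}\circ f$ is an $\eta$-chart into $X$ for some $\eta$.

Choose $z_j\in O$ tending to $z$. The numbers $r_j=\operatorname{dist}(z_j,X\setminus O)$ are positive and tend to zero. Conjugate $h$ by a homothety so that the tangent is normalized, $z_j\in I$ and $1\le r_j<p$. Call the resulting chart $h_j$.

By Lemma 2.4, a subsequence converges to a quasisymmetric homeomorphism of a tangent that fixes a ball pointwise. By Theorem 3.5 this limit is the identity. Proposition 4.1 then shows that $h_j$ is the identity on the ball of radius $2p$ about $z_j$ for large $j$. This contradicts the definition of $r_j$. Thus $O$ is open and closed in $U$. ∎

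For the next three statements, fix an $\eta$-chart $f$ from an open set $U\subset X$ into $X'$, and a compact set $Z\subset U$. We consider only cells $Q$ with $X\cap Q\subset Z$.

Let $\lambda(Q)$ be the least integer power of $p'$ that exceeds $2\eta(2)\operatorname{diam}f(X\cap Q)$. If $R$ is the union of $Q$ and an adjacent cell, quasisymmetry gives
$$\operatorname{diam}f(X\cap R)<\lambda(Q).\tag{4.1}$$
Choose a grid cube $Q^*$ for $X'$, of side $\lambda(Q)$, that meets $f(X\cap Q)$. The *type* of $Q$ is the map
$$\alpha_{Q^*}^{-1}\circ f\circ\alpha_Q:K\to\mathbb R^n .$$

**Proposition 4.3.** *There are only finitely many types.*

*Proof.* Suppose that cells $Q_j$ have pairwise distinct types. Their sides tend to zero. The maps $f_j=\alpha_{Q_j^*}^{-1}\circ f\circ\alpha_{Q_j}$ are $\eta$-charts between normalized tangents, defined on larger and larger balls about $0$. They satisfy the hypotheses of Lemma 2.4. Let $f_\infty:X_\infty\to X'_\infty$ be the limit of a subsequence.

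For large $j$, the maps $f_\infty^{-1}\circ f_j$ are charts from $X_\infty\cap B(0,4\sqrt n)$ into $X_\infty$. They have a common distortion function and converge uniformly to the identity. By Proposition 4.1, $f_j=f_\infty$ on $K$ for large $j$, a contradiction. ∎

For a power $\lambda$ of $p'$, let $P_\lambda$ be the union of the sets $\alpha_Q(K')$ over *all* grid cubes $Q$ of side $\lambda$ for $X'$, whether or not they are cells. This is a periodic set containing $X'$.

**Lemma 4.4.** *Let $R$ be the union of a cell $Q$ and an adjacent cell. If $\lambda\ge\lambda(Q)$, then $f(X\cap R^\circ)$ is open in $P_\lambda$.*

*Proof.* The sets $P_\lambda$ and $X'$ agree near every point of $X'$ that is not on the boundary of a hole of diameter at least $\lambda$.

Suppose that $t\in X\cap R^\circ$ and $f(t)\in\partial D'$. By Lemma 2.2(1), applied to $f^{-1}$, the point $t$ lies on the boundary of a hole $D$. Since $\partial R\subset X$, we have $D\subset R$. Hence $\partial D'=f(\partial D)$ by Lemma 2.2(2), and $\operatorname{diam}D'<\lambda$ by (4.1). ∎

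A *row* is a sequence of cells $Q_i=Q_0+i\ell e$, $0\le i\le M$, of side $\ell$, where $e$ or $-e$ is a coordinate vector.

**Lemma 4.5.** *There are integers $m<M_0$, depending on $f$ and $Z$, with the following property. For every row with $M\ge M_0$ there are $d\in\{1,\dots,m\}$ and $w\in\mathbb R^n$ such that*
$$f(t+d\ell e)=f(t)+w\qquad(t\in X\cap Q_i,\ 0\le i\le M-d).$$

*Proof.* Let $\nu$ be the number of types, and put $m=2^{\nu+1}$. Choose an integer $k\ge1$ with $\eta(1/k)<2/3$, and let $M_0=(2k+4)m$. Write $\lambda_i=\lambda(Q_i)$.

Begin with $m$ consecutive indices in the middle of the row. Select one at which $\lambda_i$ is largest, delete it, and repeat in the longer of the two remaining intervals. This selects at least $\nu+1$ indices. Two of them, $j$ and a later selected $j'$, have the same type. By construction,
$$\lambda_i\le\lambda_j\quad\text{for all }i\text{ between }j\text{ and }j'\text{, inclusive}.\tag{4.2}$$
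Reversing the row if necessary, assume that $d=j'-j>0$.

Let $\tau$ be translation by $d\ell e$, and put $A=\alpha_{Q_{j'}^*}\circ\alpha_{Q_j^*}^{-1}$. This is a homothety of ratio $a=\lambda_{j'}/\lambda_j\le1$, and it takes $P_{\lambda_j}$ onto $P_{\lambda_{j'}}$. Consider the statement
$$f\circ\tau=A\circ f\quad\text{on }X\cap Q_i.\tag{$*_i$}$$
It holds for $i=j$, since the types agree. Because $a$ is a power of $p'$, statement $(*_i)$ implies $\lambda_{i+d}=a\lambda_i$.

Suppose that $(*_i)$ holds and that $\lambda_i\le\lambda_j$. Then $\lambda_{i+d}\le\lambda_{j'}$. Let $R=Q_i\cup Q_{i\pm1}$, where $0\le i\pm1\le M-d$. By Lemma 4.4, both $f\circ\tau$ and $A\circ f$ are local quasisymmetries from $X\cap R^\circ$ to $P_{\lambda_{j'}}$. By Lemma 2.1(2), this domain is connected and dense in $X\cap R$. Proposition 4.2 therefore gives $(*_{i\pm1})$.

By induction, $(*_i)$ holds and $\lambda_i\le\lambda_j$ for $j\le i\le M-d$. The inequality comes from (4.2) when $i\le j'$, and from $\lambda_i=a\lambda_{i-d}$ when $i>j'$.

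Suppose that $a<1$. Then $a\le1/3$. For $t\in X\cap Q_j$ we have $f(\tau^kt)=A^kf(t)$, and so
$$|f(\tau^kt)-f(t)|\le\tfrac32|f(\tau t)-f(t)|\le\tfrac32\eta(1/k)\,|f(\tau^kt)-f(t)|.$$
This is impossible. Thus $A$ is a translation.

Now $(*_i)$ implies $\lambda_i=\lambda_{i+d}$. The same induction therefore runs backwards from $j$ to $0$. ∎

**Theorem 4.6.** *Let $U$ and $U'$ be fractafolds modelled on cubical carpets in $\mathbb R^n$, with $U$ connected. Every local quasisymmetry $f:U\to U'$ is the restriction of an invertible affine map of $\mathbb R^n$.*

*Proof.* A nonempty open subset of a fractafold affinely spans $\mathbb R^n$. It therefore suffices to show that $f$ is affine near each point $z$.

Near $z$, the map $f$ is an $\eta$-chart from a tangent $X$ into a tangent $X'$. Let $V$ be the union of the cells of a small side $\ell_0$ that contain $z$. Then $Z=X\cap V$ is a compact neighborhood of $z$ in the domain of the chart. We consider only cells in $V$.

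The union of a row of any length is a box. Call its edges in the direction $e$ the *long edges* of the row. We claim that $f$ is affine on every long edge $J$. By (C1), $J$ is also a long edge of rows of arbitrarily small cells. By Lemma 4.5, there are arbitrarily small $\delta>0$ for which $f(t+\delta e)-f(t)$ is constant as long as $t,t+\delta e\in J$. The claim follows by continuity.

Fix a cell $Q_0\subset V$ of side $\ell_0$ and a vertex $v$ of $Q_0$. Let $A$ be the affine map that agrees with $f$ on the $n$ edges of $Q_0$ issuing from $v$. Call a cell *good* if $f=A$ at all its vertices.

Let $\ell$ be so small that $\ell_0/\ell>M_0$, and let $Q\subset Q_0$ be the cell of side $\ell$ at $v$. In each coordinate direction, $Q$ begins a row running along an entire edge of $Q_0$. By Lemma 4.5, $f$ has the same derivative along all the long edges of this row. One of them is the edge of $Q_0$. Hence $f-A$ is constant on every edge of $Q$, and $Q$ is good.

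A cell adjacent to a good cell is good. Indeed, the two form a row, and each long edge of this row contains two vertices of the good cell. By Lemma 2.1(1), all cells of side $\ell$ in $V$ are good. Letting $\ell\to0$ gives $f=A$ on $Z$. ∎

**Corollary 4.7.** *Every quasisymmetric homeomorphism between two cubical carpets in $\mathbb R^n$ is the restriction of a symmetry of $I$.*

*Proof.* The map is affine, and both carpets have convex hull $I$. An affine bijection of a cube is an isometry. ∎

**Corollary 4.8.** *Let $f$ be a local quasisymmetry from a nonempty connected open subset of a tangent of $S_p^n$ to a tangent of $S_{p'}^n$. Then $p=p'$, and $f$ is a similarity whose linear part is a signed permutation matrix times a power of $p$. If $f$ is defined on the whole tangent, this similarity takes cells onto cells.*

*Proof.* By Theorem 4.6 and Lemma 2.2, $f$ is affine and takes every bounded hole whose boundary is in its domain onto a bounded hole. These holes are axis-parallel cubes, so the linear part is a multiple of a signed permutation matrix.

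The Hausdorff dimension $\log(p^n-1)/\log p$ is strictly increasing in $p$, so $p=p'$. The sides of the holes are powers of $p$, which gives the ratio. Finally, a cell is obtained by dilating its central hole by the factor $p$ about its center. ∎

Thus quasisymmetrically equivalent weak tangents of standard carpets are isometric up to scale. For tangents invariant under dilation by $p$, such as those at corners, no change of scale is needed. For $n=2$ this proves the conjecture of Bonk and Merenkov.

## 5 Symmetries of the fractafold bundle

In this section we pass to the large scale and identify the symmetries between the fibers $L(x)$. Recall that $f:X\to X'$ is a *quasi-isometry* if, for some $\Lambda\ge1$ and $b\ge0$, its image is $b$-dense and
$$\Lambda^{-1}|s-t|-b\le|f(s)-f(t)|\le\Lambda|s-t|+b.$$
As in the work of Kleiner and Leeb [13], we study $f$ through its rescaled limits.

**Theorem 5.1.** *Let $f:X\to X'$ be a quasi-isometry between tangents of cubical carpets in $\mathbb R^n$. There is a unique affine map $A$ with $A(X)=X'$ and $\sup_X|f-A|<\infty$.*

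*Proof.* Choose $\varepsilon>0$ so that $6\Lambda\varepsilon$ is smaller than both $1/2$ and the constant of Proposition 4.1 for $\eta(a)=16\Lambda^4a$. For $z\in X$, say that an affine map $A$ *fits* $(z,R)$ if it is $2\Lambda$-bi-Lipschitz on $\mathbb R^n$ and
$$A^{-1}(X')\cap B(z,R)=X\cap B(z,R),\qquad |f-A|\le\varepsilon R\ \text{ on }X\cap B(z,R).$$

We claim that there is $R_0$ such that some map fits $(z,R)$ whenever $R\ge R_0$. Otherwise, take counterexamples $(z_j,R_j)$ with $R_j\to\infty$. Let $\alpha_j$ and $\alpha_j'$ be the homotheties of $I$ onto cells containing $z_j$ and $f(z_j)$, with sides in $[R_j,pR_j)$ and $[R_j,p'R_j)$ respectively.

Along a subsequence, the ratio of these sides converges, $\alpha_j^{-1}X\to Y$, and $\alpha_j'^{-1}X'\to Y'$. The additive errors of the maps $\alpha_j'^{-1}\circ f\circ\alpha_j$ tend to zero. So a further subsequence converges uniformly on bounded sets to a bi-Lipschitz map $\varphi$ of $Y$ onto $Y'$.

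By Theorem 4.6, $\varphi$ is affine. It has the same bi-Lipschitz bounds on $\mathbb R^n$ as on $Y$, since the chords of the boundary of a cell point in all directions. Hence $\alpha_j'\circ\varphi\circ\alpha_j^{-1}$ fits $(z_j,R_j)$ for large $j$. This proves the claim.

Suppose next that $A$ fits $(z,R)$ and $A'$ fits $(z',2R)$, where $|z-z'|\le R/2$. The map $h=A'^{-1}\circ A$ moves the points of $X\cap B(z,R)$ by at most $6\Lambda\varepsilon R$. It therefore takes this set onto an open subset of
$$A'^{-1}(X')\cap B(z',2R)=X\cap B(z',2R).$$
By Proposition 4.1, $h$ fixes an open subset of $X$ pointwise. So $A=A'$.

It follows that one map $A$ fits $(z,2^kR_0)$ for all $z\in X$ and all $k\ge0$. Thus $A(X)=X'$ and $|f-A|\le\varepsilon R_0$ on $X$. Uniqueness follows from Theorem 3.5. ∎

Let $\mathcal Q$ be the groupoid of triples $(y,f,x)$, where $x,y\in W^\infty$ and $f:L(x)\to L(y)$ is a quasisymmetric homeomorphism. By Theorems 4.6 and 5.1, we obtain the same groupoid from quasi-isometries modulo bounded distance.

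Let $\sigma$ be the shift on $W^\infty$. Recall from [12] that the Renault–Deaconu groupoid
$$\mathcal G=\{(y,l-k,x):\sigma^ly=\sigma^kx\}$$
acts on the fractafold bundle through the maps $F_{y(l)}^{-1}\circ F_{x(k)}:L(x)\to L(y)$. This embeds $\mathcal G$ in $\mathcal Q$.

For a standard carpet, the symmetry group $\Gamma_n$ of $I$ acts on $W$ by $u\circ F_i=F_{u(i)}\circ u$. It therefore acts on words and on $\mathcal G$.

**Theorem 5.2.** *Let $K=S_p^n$. The quasisymmetric homeomorphisms of $L(x)$ onto $L(y)$ are exactly the maps*
$$F_{y(l)}^{-1}\circ u\circ F_{x(k)},\qquad\text{where }u\in\Gamma_n,\quad k,l\ge0,\quad\sigma^ly=u(\sigma^kx).\tag{5.1}$$
*Hence $\mathcal Q\cong\mathcal G\rtimes\Gamma_n$. In particular, $L(x)$ and $L(y)$ are quasisymmetrically equivalent, or quasi-isometric, if and only if a symmetry of the cube takes a tail of $x$ to a tail of $y$.*

*Proof.* The maps (5.1) are similarities of $L(x)$ onto $L(y)$. Conversely, a quasisymmetric homeomorphism is given by a similarity $A$ that takes cells onto cells, by Corollary 4.8. Let $p^m$ be its ratio.

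For large $k$, the cell $A(F_{x(k)}^{-1}(I))$ contains $I$, so it equals $F_{y(k+m)}^{-1}(I)$. Thus
$$u=F_{y(k+m)}\circ A\circ F_{x(k)}^{-1}$$
belongs to $\Gamma_n$. Its linear part is independent of $k$, and hence so is $u$. Comparing $k$ with $k+1$ gives $u\circ F_{x_{k+1}}=F_{y_{k+m+1}}\circ u$ for all large $k$. This proves (5.1).

For given $x$ and $y$, the map (5.1) depends only on $l-k$ and $u$, and its linear part determines both. Composition corresponds to the semidirect product law. ∎

**Proposition 5.3.** *Let $K$ be any cubical carpet, and suppose that $x\in W^\infty$ contains every finite word. Then the identity is the only quasisymmetric homeomorphism of $L(x)$, and every quasi-isometry of $L(x)$ to itself has bounded displacement.*

*Proof.* By Theorems 4.6 and 5.1, it suffices to consider an affine map $A$ with $A(L(x))=L(x)$. Let $T$ be its linear part. The map $A_k=F_{x(k)}\circ A\circ F_{x(k)}^{-1}$ has the same linear part and preserves $L(\sigma^kx)$.

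Fix a component $D$ of $H$ and an extreme point $v$ of its closed convex hull. The sets $A_k(D)$ are holes of normalized tangents, all of the same diameter. Hence the points $A_k(v)$ lie in a single lattice $p^{-m}\mathbb Z^n$.

Put $t_k=F_{x(k)}(0)$. Then
$$A_k(v)=Tv+(1-T)t_k+p^{-k}A(0).$$
Every finite word occurs in $x$ infinitely often, so every point of $K$ is a subsequential limit of $(t_k)$. This is the observation used in [12] to produce a dense orbit. Therefore $Tv+(1-T)K\subset p^{-m}\mathbb Z^n$.

Since $K$ is connected and affinely spans $\mathbb R^n$, it follows that $T=1$. So $A$ is a translation, and Theorem 3.5 shows that it is the identity. ∎

The words in Proposition 5.3 form a dense $G_\delta$ set of full measure for the uniform Bernoulli measure.

## 6 Examples

In this section we illustrate the results with the classical carpet. We then show that affine maps other than similarities occur, and that condition (C1) cannot simply be dropped.

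**Example 6.1.** Let $K=S_3^2$. Consider its tangents at a corner of $I$, at the midpoint of a side of $I$, and at a corner of the central hole. Their unbounded holes are sectors of angles $3\pi/2$, $\pi$ and $\pi/2$. By Corollary 4.8 and Theorem 5.1, no two of these tangents are quasisymmetrically equivalent or quasi-isometric. The case proved in [4] concerns normalized quasisymmetric maps between the first and the third.

The edges of the unit cells of $L(x)$ form an infinite Sierpiński carpet graph. Its path metric is comparable to the Euclidean metric. To see this, join each of two given vertices to vertices of successively larger cells, and apply Lemma 2.1(1) at the scale of their distance. Theorem 5.2 therefore classifies these graphs up to quasi-isometry. Each class corresponds to countably many words, so there are continuum many classes. D'Angeli and Donno [6] had shown that there are uncountably many isomorphism classes.

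**Example 6.2.** Take $n=2$ and $p=6$. Let $K$ and $K'$ be the carpets defined by
$$H=\big(\tfrac13,\tfrac23\big)^2,\qquad H'=\Big(\big(\tfrac16,\tfrac13\big)\cup\big(\tfrac23,\tfrac56\big)\Big)\times\big(\tfrac13,\tfrac23\big).$$
The blowup of $K$ at the origin is
$$\{t\in[0,\infty)^2:6^kt\notin H+\mathbb Z^2\text{ for all }k\in\mathbb Z\},$$
and similarly for $K'$. The map $A(t_1,t_2)=(t_1/2,t_2)$ takes $H+\mathbb Z^2$ onto $H'+\mathbb Z^2$, so it takes one blowup onto the other.

Thus the affine maps in Theorems 4.6 and 5.1 need not be similarities. Moreover, $K$ and $K'$ have bi-Lipschitz equivalent blowups, although they are not quasisymmetrically equivalent, by Corollary 4.7.

**Example 6.3.** The product $S_3^2\times[0,1]$ is obtained by discarding a column of cubes that reaches $\partial I$, so (C1) fails. Every bi-Lipschitz homeomorphism of $[0,1]$ induces one of the product, and Theorem 4.6 is false for this set.

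The Menger sponge also violates (C1). Its complement is connected, so it has no bounded holes, and our methods do not decide whether it is rigid.

## References

[1] Bonk M., Uniformization of Sierpiński carpets in the plane, *Invent. Math.* **186** (2011), 559–665.

[2] Bonk M., Kleiner B., Merenkov S., Rigidity of Schottky sets, *Amer. J. Math.* **131** (2009), 409–443.

[3] Bonk M., Lyubich M., Merenkov S., Quasisymmetries of Sierpiński carpet Julia sets, *Adv. Math.* **301** (2016), 383–422.

[4] Bonk M., Merenkov S., Quasisymmetric rigidity of square Sierpiński carpets, *Ann. of Math.* **177** (2013), 591–643.

[5] Bonk M., Merenkov S., Square Sierpiński carpets and Lattès maps, *Math. Z.* **296** (2020), 695–718.

[6] D'Angeli D., Donno A., Isomorphism classification of infinite Sierpiński carpet graphs, arXiv:1802.09839.

[7] Daverman R.J., *Decompositions of manifolds*, Academic Press, 1986.

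[8] Deimling K., *Nonlinear functional analysis*, Springer, 1985.

[9] Dress A., Newman's theorems on transformation groups, *Topology* **8** (1969), 203–207.

[10] Heinonen J., *Lectures on analysis on metric spaces*, Springer, 2001.

[11] Heinonen J., Koskela P., Quasiconformal maps in metric spaces with controlled geometry, *Acta Math.* **181** (1998), 1–61.

[12] Ionescu M., Kumjian A., Groupoid actions on fractafolds, *SIGMA* **10** (2014), 068, arXiv:1311.3880.

[13] Kleiner B., Leeb B., Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings, *Publ. Math. IHÉS* **86** (1997), 115–197.

[14] Martin G.J., The Hilbert–Smith conjecture for quasiconformal actions, *Electron. Res. Announc. Amer. Math. Soc.* **5** (1999), 66–70.

[15] Merenkov S., Local rigidity of Schottky maps, *Proc. Amer. Math. Soc.* **142** (2014), 4321–4332.

[16] Merenkov S., Local rigidity for hyperbolic groups with Sierpiński carpet boundaries, *Compos. Math.* **150** (2014), 1928–1938.

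[17] Mj M., Pattern rigidity and the Hilbert–Smith conjecture, *Geom. Topol.* **16** (2012), 1205–1246.

[18] Newman M.H.A., A theorem on periodic transformations of spaces, *Quart. J. Math.* **2** (1931), 1–8.

[19] Ntalampekos D., *Potential theory on Sierpiński carpets*, Lecture Notes in Math., Vol. 2268, Springer, 2020.

[20] Repovš D., Ščepin E.V., A proof of the Hilbert–Smith conjecture for actions by Lipschitz maps, *Math. Ann.* **308** (1997), 361–364.

[21] Schramm O., Transboundary extremal length, *J. Anal. Math.* **66** (1995), 307–329.

[22] Strichartz R.S., Fractals in the large, *Canad. J. Math.* **50** (1998), 638–657.

[23] Wang X., Wen F., Quasisymmetry of self-similar carpets, arXiv:2611.13725.

[24] Zeng J., Su W., Quasisymmetric rigidity of Sierpiński carpets $F_{n,p}$, *Ergodic Theory Dynam. Systems* **35** (2015), 1658–1680.
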